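\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\MM}{\mathcal{M}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmT}{Theorem~\ref{truncation}}
\newtheorem*{thmD}{Theorem~\ref{degree}}
\newtheorem*{thmS}{Theorem~\ref{shape}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The asymptotic degree of Lipschitz maps]{A sharp truncation for Lipschitz maps shows that the asymptotic degree exists}
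\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 53C23; Secondary: 55P62, 49J45}
\keywords{Lipschitz maps, degree, scalable spaces, quantitative homotopy theory}

\begin{abstract}
The degree of an $L$-Lipschitz map between closed Riemannian $m$-manifolds is at most a constant times $L^m$. Gromov asked for the leading term, as $L\to\infty$, of such measures of topological complexity. In many cases their order of growth is known. We prove that the largest degree divided by $L^m$ has a limit for self-maps of every closed simply connected manifold, and for maps from any closed oriented manifold to a formal simply connected one. We also prove an analogue of Pansu's theorem for the higher homotopy groups of every scalable space: the balls of the Lipschitz norm have a limit shape, and their cardinality is asymptotic to a constant times a power of $L$. The limits are given by variational problems for closed differential forms. Our main tool is a truncation theorem which holds for all metric targets. A Lipschitz map which is locally $1$-Lipschitz outside a set of small measure becomes $(1+\eps)$-Lipschitz after composition with a map of the domain close to the identity.
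\end{abstract}
\maketitle

\section{Introduction}

The degree of a map $f\colon X\to Y$ between closed, connected, oriented Riemannian $m$-manifolds can be found by pulling back a volume form:
\[
\deg f=\frac{1}{\vol Y}\int_X f^*d\!\vol_Y .
\]
If $f$ is $L$-Lipschitz, the integrand is at most $L^m$. So the largest degree $\deg_L(X,Y)$ of an $L$-Lipschitz map is $O(L^m)$. Higher homotopy invariants obey similar bounds. Let $\|\alpha\|$ denote the infimum of the Lipschitz constants of the maps in a homotopy class $\alpha$. Whitehead's integral formula shows, for instance, that the Hopf invariant of $\alpha\in\pi_3(S^2)$ is $O(\|\alpha\|^4)$.

In 1978, Gromov~\cite{G78} asked for the first asymptotic term, as $L\to\infty$, of quantities such as the number of homotopy classes with $\|\alpha\|\le L$. He found this term for maps from an $m$-manifold to the round $m$-sphere, and he returned to the general problem in~\cite[Chapters 2 and 7]{GMS} and~\cite{GQ}. Much has since been learned about orders of growth. Manin's shadowing principle~\cite{Plato} turns systems of differential forms into maps with comparable Lipschitz constant. Manin and Weinberger~\cite{MW} showed that for general domains the number of classes need not grow like a power of $L$. Berdnikov and Manin~\cite{BM} introduced the \emph{scalable} spaces, whose real cohomology algebra embeds in their algebra of forms, and proved Gromov's distortion conjecture for their homotopy groups. These include the simply connected compact symmetric spaces and $\#3\,\mathbb{C}P^2$, and the class is closed under products and wedges.

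For the degree, Berdnikov, Guth and Manin found exactly when the trivial bound has the right order:

\begin{theorem}[\cite{BGM}]\label{known}
Let $Y$ be a closed simply connected Riemannian $m$-manifold. If $Y$ is scalable, then $\deg_L(Y,Y)/L^m$ stays between two positive constants for large $L$. Otherwise it tends to zero.
\end{theorem}

These results stop short of the leading term. Does $\deg_L(X,Y)/L^m$ converge, or can some scales be more efficient than others? Do large balls in $\pi_m(Y)$ approach a definite shape, as balls in nilpotent groups do by Pansu's theorem~\cite{Pansu}?

One would like to cut a piece from an efficient map and fill $X$ with small copies of it. The difficulty lies in the seams between the copies. For the degree of maps to a sphere we can make the map constant along the seams. We cannot do so for a target such as $\mathbb{C}P^2$, since a map of a $4$-cube to $\mathbb{C}P^2$ which is constant on the boundary has degree zero. The methods of~\cite{Plato,BM} multiply the Lipschitz constant by a fixed factor. As the Lipschitz constant is a supremum, it is not clear that confining this loss to thin seams gains anything.

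The paper has two parts. In the first (Section~\ref{sec:brake}), we show that a loss on any set of small measure can be recovered.

\begin{thmT}
Let $X$ be a closed Riemannian manifold, $C\ge1$ and $\eps>0$. There is $\eta>0$ with the following property. Let $f$ be a $CL$-Lipschitz map from $X$ to a metric space which is locally $L$-Lipschitz outside a closed set of volume at most $\eta$. Then $f\circ\Psi$ is $(1+\eps)L$-Lipschitz for some $\Psi\colon X\to X$ which is homotopic and $\eps$-close to the identity.
\end{thmT}

For maps to a vector space, truncation with a sharp constant is due to M\"uller~\cite{Mu}, whose proof averages the values of the map. We cannot average in a general target, so our construction takes place entirely in the domain.

The second part applies this theorem. Here is the argument when $Y=\mathbb{C}P^2$, with K\"ahler form $\omega$ scaled so that $\int\omega^2=1$. Given $L_j$-Lipschitz maps $f_j$, the forms $L_j^{-2}f_j^*\omega$ have a weak limit $\varphi$ along a subsequence, and $L_j^{-4}\deg f_j\to\int_X\varphi\wedge\varphi$. Self-maps of $Y$ let us reproduce $\varphi$ at other scales, though with a poor Lipschitz constant. Near almost every point $\varphi$ is nearly constant, and a small piece of some $f_j$ provides an efficient tile for that constant. We paste these tiles into the poor map until they cover all but a small volume, and then apply Theorem~\ref{truncation}. In general we obtain

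\begin{thmD}
Let $X$ and $Y$ be closed, connected, oriented Riemannian $m$-manifolds, with $Y$ simply connected. If $Y$ is formal, or if $X=Y$, then
\[
\lim_{L\to\infty}\frac{\deg_L(X,Y)}{L^m}\quad\text{exists.}
\]
\end{thmD}

Formal targets include all simply connected closed manifolds which are K\"ahler or have dimension at most six. No condition is placed on the metrics or on the topology of $X$. For homotopy groups we have

\begin{thmS}
Let $Y$ be scalable, let $m\ge2$, and give $S^m$ any Riemannian metric. There are linear dilations $\delta_t$ of $\pi_m(Y)\otimes\R$ and a continuous function $N$ on this space, positive away from $0$, with $N(\delta_tw)=tN(w)$ and
\[
\|\alpha\|/N(\alpha)\to1\quad\text{as }\alpha\to\infty\text{ in }\pi_m(Y).
\]
Moreover $\#\{\alpha:\|\alpha\|\le L\}=(c+o(1))L^D$, where $c>0$ and $\det\delta_t=t^D$.
\end{thmS}

The unit ball of $N$ is the set of homotopy periods of the systems of closed forms which obey a pointwise constraint. We close with some questions that these theorems leave open. Two appendices supply the facts we need from rational homotopy theory and from the analysis of divergence constraints.

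\section{Slowing a map down over a set of small measure}\label{sec:brake}

Our goal in this section is a map close to the identity which stretches very little and has small derivative whenever its value lies in a given small set. We first treat neighborhoods of hyperplanes (Section~\ref{sec:walls}). We then slow a map down in one direction over an arbitrary small set, and show that one slow direction can be traded for all the others (Section~\ref{sec:trade}). Derivatives are measured in the operator norm, and $|E|$ is Lebesgue measure.

\begin{definition}
An \emph{$\eps$-brake} for an open set $E\subset\R^m$ is a map $\Psi\colon\R^m\to\R^m$ with $|\Psi-\id|\le\eps$, $\Lip\Psi\le1+\eps$, and $|D\Psi|\le\eps$ almost everywhere on $\Psi^{-1}(E)$.
\end{definition}

Since $\Psi^{-1}(E)$ is open, the last condition says that $\Psi$ is $\eps$-Lipschitz near each of its points.

\begin{theorem}\label{brake}
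For each $m$ and $\eps>0$ there is $\eta>0$ such that every open $E\subset\R^m$ with $|E|\le\eta$ has an $\eps$-brake.
\end{theorem}

Before proving this, we deduce the truncation theorem.

\begin{theorem}\label{truncation}
Let $X$ be a closed Riemannian manifold, $C\ge1$ and $\eps>0$. There is $\eta>0$ with the following property. Let $f$ be a $CL$-Lipschitz map from $X$ to a metric space which is locally $L$-Lipschitz outside a closed set of volume at most $\eta$. Then $f\circ\Psi$ is $(1+\eps)L$-Lipschitz for some $\Psi\colon X\to X$ which is homotopic and $\eps$-close to the identity.
\end{theorem}

\begin{proof}
Choose $\eps_1>0$ with $(1+\eps_1)^2\le1+\eps$. Embed $X$ isometrically in a Euclidean space, and take an open tubular neighborhood on which the projection $\pi$ to $X$ has $|D\pi|\le1+\eps_1$. Let $\eps_2\le\eps_1/C$ be smaller than its radius. Enlarge the closed set to an open set $E$ of volume at most $2\eta$. If $\eta$ is small, $\pi^{-1}(E)$ has an $\eps_2$-brake $\Psi_0$. Put $\Psi=\pi\circ\Psi_0|_X$. The local Lipschitz constant of $f\circ\Psi$ is at most $CL(1+\eps_1)\eps_2$ on $\Psi^{-1}(E)$ and at most $(1+\eps_1)^2L$ elsewhere. Since $X$ is a length space, this bounds the global constant. Projecting the straight homotopy from $\id$ to $\Psi_0$ gives the remaining claims.
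\end{proof}

\subsection{Crossing walls}\label{sec:walls}

Our first lemma performs a homotopy a little at a time, so that most points are always at its beginning or its end. A device of this kind is familiar for loops; compare~\cite{NR}.

\begin{lemma}\label{fingers}
For $d\ge0$ and $\eps>0$ there are $M\ge1$ and $M$-Lipschitz maps $p\colon\R^d\times\R\to\R^d$ and $s\colon\R^d\times\R\to[0,1]$ such that
\begin{enumerate}
\item $(p,s)(x,\tau)=(x,0)$ for $\tau\le0$, and $(p,s)(x,\tau)=(x,1)$ for $\tau\ge1$;
\item $|p(x,\tau)-x|\le M$, and $|D_xp|\le1+\eps$ almost everywhere;
\item $|D_xp|\le\eps$ almost everywhere on $\{0<s<1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\langle u\rangle=\min(1,\max(0,u))$. For $d=0$, take $s=\langle\tau\rangle$. For $d=1$, fix a small $b>0$ and let
\[
s(x,\tau)=\big\langle(\tau-\dist(x,\Z))/b\big\rangle .
\]
The set $T_\tau=\{x:0<s(x,\tau)<1\}$ is $1$-periodic, with measure $w(\tau)\le2b$ in each period. It is empty for $\tau\le0$ and for $\tau\ge1$. Put
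\[
p(x,\tau)=\frac1{1-w(\tau)}\int_0^x\mathbf 1_{\R\setminus T_\tau}.
\]
This fixes the integers. It is Lipschitz in $\tau$, because $T_\tau$ and $T_{\tau'}$ differ by measure at most $4|\tau-\tau'|$ per period. Also $0\le\bdy_xp\le(1-2b)^{-1}$, and $\bdy_xp=0$ where $0<s<1$. Let $M_1\ge1$ be a Lipschitz constant for these two functions.

For general $d$, take $\Lambda$ large, put $\lambda_i=\Lambda^{d-i}$ and $s_0=\tau$, and define
\[
s_i=s(x_i/\lambda_i,s_{i-1}),\qquad p_i=\lambda_i\,p(x_i/\lambda_i,s_{i-1}),\qquad 1\le i\le d.
\]
The required maps are $(p_1,\dots,p_d)$ and $s_d$. The matrix $(\bdy p_i/\bdy x_j)$ is triangular. Its diagonal entries lie in $[0,(1-2b)^{-1}]$, and its other entries have size at most $M_1^{d}/\Lambda$. If some $s_i$ is $0$ or $1$, so are all later ones. Hence $0<s_d<1$ forces every diagonal entry to vanish.
\end{proof}

\begin{lemma}\label{wall}
For each $\eps>0$ there is $K_1\ge1$ with the following property. For every hyperplane $\Pi\subset\R^m$ and $t>0$, there is a $(1+\eps)$-Lipschitz map $W$ of $\R^m$ with $|W-\id|\le K_1t$ which is $\eps$-Lipschitz near every $x$ such that $\dist(W(x),\Pi)<t$.
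\end{lemma}

\begin{proof}
We may take $t=1$ and $\Pi=\{z=0\}$ in coordinates $(x,z)\in\R^{m-1}\times\R$. Apply Lemma~\ref{fingers} with $\eps/2$. For $|z|\le R$, let $\tau=(z+R)/2R$ and
\[
W(x,z)=\big(\lambda p(x/\lambda,\tau),\ 2s(x/\lambda,\tau)-1\big).
\]
For $\pm z\ge R$, let $W(x,z)=(x,z\mp(R-1))$. In the middle region $DW$ consists of the block $D_xp$ and terms of size $O(M/\lambda+\lambda M/R)$. These are less than $\eps/2$ if we choose $\lambda$ and then $R$ large. The image lies in $\{|z|<1\}$ only where $0<s<1$.
\end{proof}

Next we cross all the walls of a Whitney decomposition at once. Call a bounded function $r\colon\R^m\to[0,\infty)$ a \emph{gauge} if $\Lip r\le1/(100\sqrt m)$. Let $\QQ(r)$ be the family of maximal closed dyadic cubes $Q$ whose side $\ell(Q)$ is at most $\min_Qr$. The parent of such a cube contains a point where $r<2\ell(Q)$, so
\begin{equation}\label{whitney}
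\ell(Q)/2\le r\le3\ell(Q)\quad\text{on the concentric cube }5Q.
\end{equation}
These cubes form a locally finite tiling of $\{r>0\}$. The \emph{$t$-shell} of $Q$ is the set of points of $Q$ at distance at most $t\ell(Q)$ from $\bdy Q$.

\begin{lemma}\label{shells}
For each $\eps>0$ there is $t_0\in(0,1/4)$ such that for every gauge $r$ there is a $(1+\eps)$-Lipschitz map $W$ of $\R^m$ with $|W-\id|\le r$ which is $\eps$-Lipschitz near every $x$ for which $W(x)$ lies in the $t_0$-shell of a cube of $\QQ(r)$.
\end{lemma}

\begin{proof}
By~\eqref{whitney}, each cube $3Q$ meets a bounded number of others. So the pairs $(Q,F)$, where $F$ is a facet of $Q$, fall into $n=n(m)$ classes such that the cubes $3Q$ in each class are disjoint. Fix a small $\eps_1\in(0,1)$, and let $K_1$ be the corresponding constant of Lemma~\ref{wall}. Put $t_i=(100K_1)^it_0$, with $t_0$ so small that $K_1t_n\le\eps_1/100$.

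For $(Q,F)$ in class $i$, let $W_{Q,F}$ be the map of Lemma~\ref{wall} for the hyperplane of $F$ and $t=t_i\ell(Q)$. Let $\chi_Q$ be a $2/\ell(Q)$-Lipschitz cutoff, equal to $1$ on $2Q$ and to $0$ outside $3Q$. Define
\[
W_i=\id+\sum_{(Q,F)\text{ in class }i}\chi_Q\,(W_{Q,F}-\id),\qquad W=W_1\circ\dots\circ W_n .
\]
Then $|W_i-\id|\le2K_1t_ir$. Thus $W_i$ is continuous, and is the identity where $r=0$. Elsewhere it is locally $(1+2\eps_1)$-Lipschitz, so it is globally $(1+2\eps_1)$-Lipschitz. As we apply $W_n,\dots,W_1$ to a point, the value of $r$ changes by a factor of at most $2$. In particular $|W-\id|\le8K_1t_nr\le r$.

Suppose that $W(x)\in Q$ is within $t_0\ell$ of the facet $F$, where $\ell=\ell(Q)$ and $(Q,F)$ is in class $i$. Let $y=W_{i+1}\circ\dots\circ W_n(x)$. All the intermediate points have $r\le6\ell$, so
\[
|y-W(x)|\le24K_1t_i\ell<\ell/2,\qquad|W_i(y)-W(x)|\le24K_1t_{i-1}\ell .
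\]
By the first inequality, $W_i=W_{Q,F}$ near $y$. By the second, $W_i(y)$ is at distance less than $t_i\ell$ from the hyperplane of $F$. Hence $W$ is $\eps_1(1+2\eps_1)^n$-Lipschitz near $x$. The lemma follows if $\eps_1$ is small enough.
\end{proof}

\subsection{Trading one slow direction for the others}\label{sec:trade}

If we may stretch one coordinate by a bounded factor, then we can slow down all the remaining ones.

\begin{lemma}\label{stack}
Assume Theorem~\ref{brake} in dimension $m-1$. For each $\eps\in(0,1)$ there is $K_0\ge1$ such that for each $t>0$ there is $\theta>0$ with the following property. For every open $E\subset\R^{m-1}\times\R$ with $|E|\le\theta$, there is a map $\Xi=(\Xi',\Xi_m)$ of $\R^{m-1}\times\R$ with
\[
|\Xi-\id|\le t,\qquad\Lip\Xi_m\le K_0,\qquad\Lip\Xi'\le1+\eps,
\]
and $|D\Xi'|\le\eps$ almost everywhere on $\Xi^{-1}(E)$.
\end{lemma}

\begin{proof}
By scaling, it suffices to treat $t=5$. Apply Lemma~\ref{fingers} with $\eps_1=\eps/8$, and put $\lambda=\eps_1/M$. For each integer $k$, choose $z_k\in[2k,2k+1]$ so that the slice $E_k=\{x:(x,z_k)\in E\}$ has measure at most $\theta$. If $\theta$ is small, each $E_k$ has an $(\eps_1\lambda/M)$-brake $\psi_k$.

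For $z_k\le z\le z_{k+1}$, let $\tau=(z-z_k)/(z_{k+1}-z_k)$, $\bar p=\lambda p(x/\lambda,\tau)$ and $\bar s=s(x/\lambda,\tau)$. Define
\[
\Xi(x,z)=(1-\bar s)\,\big(\psi_k(\bar p),z_k\big)+\bar s\,\big(\psi_{k+1}(\bar p),z_{k+1}\big).
\]
The definitions on adjacent layers agree, and $|\Xi-\id|\le5$. Since $|D\bar s|\le M/\lambda$, we may take $K_0=3M/\lambda$. The contribution of $D\bar s$ to $D\Xi'$ is at most $(M/\lambda)\sup|\psi_{k+1}-\psi_k|\le2\eps_1$. Also $|D\bar p|\le1+2\eps_1$, so $\Lip\Xi'\le1+6\eps_1$.

On $\{0<\bar s<1\}$ we have $|D\bar p|\le2\eps_1$, and hence $|D\Xi'|\le5\eps_1$. On $\{\bar s=0\}$ we have $D\Xi'=D(\psi_k\circ\bar p)$ almost everywhere. If the image of such a point lies in $E$, then $\psi_k(\bar p)\in E_k$, so $\psi_k\circ\bar p$ is $2\eps_1$-Lipschitz nearby. The set $\{\bar s=1\}$ is treated in the same way.
\end{proof}

To pay for the stretching we need a map which is already slow in one direction. It comes from the following linear statement, proved in Appendix~\ref{app:field}. Let $\mathcal S_0$ be the set of symmetric positive semidefinite matrices of trace at most $1$, and let $\mathcal S_1$ consist of those of trace $1$.

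\begin{proposition}\label{field}
For each $\kappa>0$ there is $\eta>0$ such that for every open $\Omega\subset\R^m$ with $|\Omega|\le\eta$ there is a Lipschitz vector field $v$ with $|v|\le\kappa$, with $Dv$ within $\kappa$ of $\mathcal S_0$ almost everywhere, and with $Dv$ within $\kappa$ of $\mathcal S_1$ almost everywhere on $\Omega$.
\end{proposition}

\begin{lemma}\label{room}
For $K\ge1$, $\eps\in(0,1)$ and $\theta>0$ there is $\eta>0$ with the following property. For every open $E\subset\R^m$ with $|E|\le\eta$, there are a gauge $r\le\eps$ and a $(1+\eps)$-Lipschitz map $T$ with $|T-\id|\le\eps$ and $T^{-1}(E)\subset\{r>0\}$, such that for each $Q\in\QQ(r)$
\begin{enumerate}
\item $|\bdy_\nu T|\le1/K$ almost everywhere on $Q$, for some unit vector $\nu=\nu_Q$;
\item $|Q\cap T^{-1}(E)|\le\theta|Q|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K'=2mK$ and $\kappa=\eps/(10K')$. We will choose small constants $\beta$, $\theta'$ and $\eta$, in that order. Let $\Omega\supset E$ be the union of the open balls in which $E$ has density greater than $\theta'$. The maximal inequality gives $|\Omega|\le3^m\eta/\theta'$. So for small $\eta$ we have a field $v$ from Proposition~\ref{field}, and $d(x)=\dist(x,\R^m\setminus\Omega)$ is at most $\eps$.

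Let $V(x,s)$ be the convolution of $v$ with a standard mollifier of radius $s$, with $V(x,0)=v(x)$, and put $v_1(x)=V(x,\kappa d(x))$. This field is Lipschitz, satisfies $|v_1|\le\kappa$, and equals $v$ outside $\Omega$. On $\Omega$ its derivative is within $2\kappa$ of $A(x)=(D_xV)(x,\kappa d(x))$, because $|\bdy_sV|\le\Lip v\le2$. By convexity, $A(x)$ is within $\kappa$ of $\mathcal S_1$. Thus $\Phi=\id+K'v_1$ is $3K'$-Lipschitz and satisfies
\[
(\Phi(x)-\Phi(y))\cdot(x-y)\ge(1-3K'\kappa)|x-y|^2 .
\]
It follows that $\Phi$ is a bi-Lipschitz homeomorphism of $\R^m$. Its inverse $T$ is $(1+\eps)$-Lipschitz, and $|T-\id|\le\eps$.

The first derivatives of $D_xV$ are $O(1/s)$. So there is $\beta=\beta(m,\kappa)\le1/2$ such that $|A-A(x_0)|\le\kappa$ on the ball $B(x_0,\beta d(x_0))$, for each $x_0\in\Omega$. On this ball, $Dv_1$ is within $4\kappa$ of a single matrix of $\mathcal S_1$. That matrix has a unit eigenvector $\nu$ with eigenvalue at least $1/m$. Hence $D\Phi\,\nu=\Lambda\nu+w$, with $\Lambda\ge2K$ and $|w|\le1/2$. Applying $DT$, we get $|DT\,\nu|\le2/\Lambda\le1/K$ almost everywhere on the image of the ball under $\Phi$.

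Now $r=\beta\,(d\circ T)/(200\sqrt m)$ is a gauge, and $\{r>0\}=T^{-1}(\Omega)$. Let $Q\in\QQ(r)$, and let $x_0$ be the image of its center under $T$. Then $T(Q)\subset B(x_0,\beta d(x_0))$, which proves (1). The ball $B(x_0,2d(x_0))$ is not contained in $\Omega$, so
\[
|Q\cap T^{-1}(E)|\le(3K')^m\,\theta'\,|B(x_0,2d(x_0))| .
\]
By~\eqref{whitney}, $d(x_0)\le600\sqrt m\,\ell(Q)/\beta$. This proves (2) if $\theta'$ is small enough.
\end{proof}

We can now assemble the brake.

\begin{proof}[Proof of Theorem~\ref{brake}]
We use induction on $m$. For $m=0$ a set of measure less than $1$ is empty. For $m\ge1$ it is enough to find a $7\eps$-brake when $\eps<1/10$. Take $K_0$ from Lemma~\ref{stack} and $t_0$ from Lemma~\ref{shells}, and then take $\theta$ from Lemma~\ref{stack} with $t=\eps t_0$. Apply Lemma~\ref{room} with $K=2K_0/\eps$ to obtain $\eta$, $T$ and $r$.

For $Q\in\QQ(r)$, apply Lemma~\ref{stack} to $T^{-1}(E)\cap\operatorname{int}Q$, using $\ell(Q)$ as the unit of length and $\nu_Q$ as the last axis. This gives a map $\Xi_Q$ with $|\Xi_Q-\id|\le\eps t_0\ell(Q)$. On $Q$, set
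\[
\Xi=\id+\chi\,(\Xi_Q-\id),\qquad\chi(x)=\min\Big(1,\frac{\dist(x,\bdy Q)}{t_0\ell(Q)}\Big).
\]
Then $\Xi$ fixes $\bdy Q$ and maps $\operatorname{int}Q$ into itself. Extended by the identity where $r=0$, it is a continuous map of $\R^m$.

On $Q$, the component of $\Xi$ orthogonal to $\nu_Q$ is $(1+2\eps)$-Lipschitz, and the component along $\nu_Q$ is $2K_0$-Lipschitz. Since $Q$ is convex, we also have
\[
|T(a)-T(b)|\le(1+\eps)|(a-b)^\perp|+|(a-b)\cdot\nu_Q|/K\qquad(a,b\in Q).
\]
So $T\circ\Xi$ is $(1+5\eps)$-Lipschitz on each cube. It equals $T$ where $r=0$, so it is $(1+5\eps)$-Lipschitz on $\R^m$.

If $T(\Xi(x))\in E$, then $x$ lies in some cube $Q$. Suppose that $x$ is not in the $t_0$-shell of $Q$. Then $\Xi=\Xi_Q$ near $x$, and $\Xi_Q(x)\in T^{-1}(E)\cap\operatorname{int}Q$. The orthogonal component of $\Xi$ is therefore $\eps$-Lipschitz near $x$, and $T\circ\Xi$ is $3\eps$-Lipschitz there. The map $W$ of Lemma~\ref{shells} takes care of the shells. We conclude that $\Psi=T\circ\Xi\circ W$ is a $7\eps$-brake for $E$.
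\end{proof}

\section{Describing large maps by differential forms}

We now begin the second part of the paper. From here on, $Y$ is a simply connected finite simplicial complex with a metric bi-Lipschitz equivalent to a simplexwise linear one. Closed simply connected Riemannian manifolds are examples. The cohomology of $Y$ is taken with real coefficients, and $I=[0,1]$.

\subsection{Background on scalable spaces}

A \emph{flat form} is a bounded measurable form with bounded differential. We use the following facts~\cite{Whitney},~\cite[Section 2]{BM}. The algebra $\Omega_\flat$ of flat forms computes cohomology, and an exact flat form on $Y$ has a primitive of comparable norm. Flat forms pull back under Lipschitz maps, and the pullback of a fixed $n$-form under $f$ has norm $O((\Lip f)^n)$. A sequence of forms which is bounded along with its differentials has a subsequence which converges \emph{weakly}, that is, on every flat chain. Weak limits commute with $d$, with wedge products, and with pullback by a fixed Lipschitz map. In particular they commute with restriction to a face. On a cube or a closed manifold, weak convergence of such a sequence is the same as weak-$*$ convergence in $L^\infty$.

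\begin{definition}[\cite{BM}]
The space $Y$ is \emph{scalable} if there is an algebra homomorphism $e\colon H^*(Y)\to\Omega_\flat(Y)$ which sends each class to a closed form representing it.
\end{definition}

Scalable spaces are formal. We will need four known results about them.

\begin{theorem}\label{inputs}
Let $Y$ be scalable.
\begin{enumerate}
\item \cite[Theorem A(iii)]{BM} Every nullhomotopic $\lambda$-Lipschitz map $\bdy I^{k+1}\to Y$ has an $A(\lambda+1)$-Lipschitz extension to $I^{k+1}$, where $A=A(k,Y)$.
\item \cite[Theorem A(ii)]{BM} There is an infinite set $\mathcal P$ of positive integers, with bounded ratios between consecutive elements, such that for $p\in\mathcal P$ some $O(p)$-Lipschitz self-map of $Y$ multiplies each $H^n(Y)$ by $p^n$.
\item \cite{Weights} There is a positive integer $z_0$ such that for every positive multiple $z$ of $z_0$, some self-map of $Y$ multiplies each $H^n(Y)$ by $z^n$.
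\end{enumerate}
In the other direction:
\begin{enumerate}
\setcounter{enumi}{3}
\item \cite{BGM} A closed, formal, simply connected $m$-manifold is scalable if its cohomology algebra embeds in $\bigwedge^*\R^m$.
\end{enumerate}
\end{theorem}

\subsection{Profiles and their periods}

Fix a scalable $Y$ and a homomorphism $e$. As in~\cite{BM}, we study large maps through scaling limits of the forms they pull back.

\begin{definition}
A \emph{profile} on a compact manifold or complex $Z$ is a homomorphism $\varphi$ of graded algebras from $H^*(Y)$ to the closed flat forms on $Z$. We put $(\delta_t\varphi)(a)=t^n\varphi(a)$ for $a\in H^n(Y)$. Given scales $L_j\to\infty$, a sequence of maps $f_j\colon Z\to Y$ is \emph{$C$-bounded} if $\Lip f_j\le CL_j$. A bounded sequence has \emph{limit} $\varphi$ if $\delta_{1/L_j}(f_j^*e)\to\varphi$ weakly.
\end{definition}

Every bounded sequence has a subsequence whose limit is a profile. On $I^m$ we metrize weak convergence of bounded sets of profiles by
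\[
\dist(\varphi,\varphi')=\sup_{a,\zeta}\Big|\int_{I^m}(\varphi(a)-\varphi'(a))\wedge\zeta\Big| .
\]
Here $a$ runs over a fixed homogeneous basis of $H^*(Y)$, and $\zeta$ over the smooth forms supported in the interior with $\|\zeta\|_{C^1}\le1$.

The next two propositions are consequences of Sullivan's theory and Manin's shadowing principle. We derive them in Appendix~\ref{app:models}. In both, $k\ge2$, and $S$ is an oriented Riemannian $k$-sphere or the boundary of a $(k+1)$-dimensional box.

\begin{proposition}\label{periods}
There are linear maps $\delta_t$ of $\pi_k(Y)\otimes\R$, diagonal in a fixed basis with entries $t^w$ for integers $w\ge k$, and a map $\per$ from profiles on $S$ to $\pi_k(Y)\otimes\R$, such that
\[
\per(f^*e)=[f],\qquad\per(\delta_t\varphi)=\delta_t\per(\varphi).
\]
The map $\per$ is continuous under weak convergence of bounded sequences.
\end{proposition}

So if $f_j\colon S\to Y$ has limit $\varphi$, then $\delta_{1/L_j}[f_j]\to\per(\varphi)$.

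\begin{proposition}\label{shadows}\leavevmode
\begin{enumerate}
\item For any scales $L_j\to\infty$, every profile on $S$ is the limit of a bounded sequence.
\item Let $\xi$ be a profile on $I^m$ with constant coefficients, and let $L\ge1$. There is an $AL$-Lipschitz map $G\colon I^m\to Y$ such that for each basis element $a\in H^n(Y)$, $n>0$, we have $G^*e(a)-L^n\xi(a)=d\beta$ with $\|\beta\|_\infty\le AL^{n-1}$. The constant $A$ is uniform for $\xi$ in a bounded set.
\item There are a constant $A$ and a neighborhood $U$ of $0$ in $\pi_k(Y)\otimes\R$ such that $\|\alpha\|\le AL$ whenever $\alpha\in\pi_k(Y)$, $L\ge2$ and $\delta_{1/L}\alpha\in U$.
\end{enumerate}
\end{proposition}

Call a sequence $\alpha_j\in\pi_k(Y)$ \emph{negligible} if $\delta_{1/L_j}\alpha_j\to0$. By (3), such a sequence has $\|\alpha_j\|=o(L_j)$. So there are radii $\rho_j\to0$ for which $\alpha_j$ is represented by an $L_j$-Lipschitz map of a $k$-ball of radius $\rho_j$, with any prescribed constant boundary value. This lets us \emph{add} $\alpha_j$ to a given map on a ball of radius $2\rho_j$. We precompose with the $2$-Lipschitz radial map which collapses the inner ball, and place the representative there. In a Euclidean ball, this at most doubles a bound $C\ge1$.

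\section{When can two maps be glued together?}

We show here that two maps of a cube can be joined across a thin collar whenever their rescaled forms are weakly close. It is essential that the loss in the Lipschitz constant does not depend on the width of the collar.

\begin{definition}
Let $Z$ be a finite cubical complex. A \emph{short homotopy with bound $C$} from $F_j$ to $G_j$ is a sequence of homotopies $H_j\colon Z\times[0,t_j]\to Y$ from $F_j$ to $G_j$, defined for large $j$, such that $t_j\to0$ and $H_j$ is $CL_j$-Lipschitz over each cell.
\end{definition}

We may always increase $t_j$ by stretching time linearly, and we do so without comment. For $a\in H^n(Y)$, the homotopy formula gives
\begin{equation}\label{homotopy}
H_j^*e(a)-\pr^*F_j^*e(a)=d\beta_j,\qquad\|\beta_j\|_\infty=O(t_jL_j^n),
\end{equation}
where $\pr$ is the projection to $Z$. So if $F_j$ has limit $\varphi$, then $H_j$, stretched to $Z\times I$, has limit $\pr^*\varphi$, and $G_j$ has limit $\varphi$. On a cube there is a converse.

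\begin{lemma}\label{short}
For each $k\ge0$ and $C\ge1$ there is $C'$ with the following property. Let $\sigma$ be a $k$-cube of any size, and let $F_j,G_j\colon\sigma\to Y$ be $C$-bounded sequences with the same limit.
\begin{enumerate}
\item Suppose that a short homotopy over $\bdy\sigma$ has bound $C$ and extends to continuous homotopies from $F_j$ to $G_j$. Then it extends to a short homotopy from $F_j$ to $G_j$ with bound $C'$.
\item There is a short homotopy from $F_j$ to $G_j$ with bound $C'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=0$ we use paths of bounded length. We proceed by induction, starting with a construction that serves for both parts. For (1), let $Z$ be a subdivision of $\sigma$ into cubes of side $h$, and let $Z_0=\bdy\sigma$. For (2), let $Z$ consist of $\sigma$ and its faces, and let $Z_0$ be empty.

Suppose that (1) is known in dimension $i$, and that we have a short homotopy over $Z_0\cup Z^{(i-1)}$ which extends continuously over the $i$-cells. Use (1) to extend it to a short homotopy over those cells. The obstruction to extending over an $(i+1)$-cell $\tau$ is the class $o_j(\tau)\in\pi_{i+1}(Y)$ of the resulting map on $\bdy(\tau\times I)$. It vanishes if $i=0$. If $i\ge1$, then by~\eqref{homotopy} and our hypothesis, this sequence of maps has the same limit as $F_j\circ\pr$. The latter maps are nullhomotopic, so Proposition~\ref{periods} shows that $o_j(\tau)$ is negligible.

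The cocycle $o_j$ is a coboundary relative to $Z_0$. Indeed, $H^{i+1}(Z,Z_0;\pi_{i+1}(Y))$ vanishes unless we are in case (1) with $i+1=k$, and in that case the class of $o_j$ vanishes by hypothesis. The integral cohomology of $(Z,Z_0)$ is torsion-free, so there is an integer matrix $P$ with $\bdy^*P\bdy^*=\bdy^*$, where $\bdy^*$ is the coboundary on $i$-cochains. Thus $o_j=\bdy^*(Po_j)$. As $P$ does not depend on $j$, the values of $Po_j$ are negligible. We add these classes, with the appropriate signs, in small balls inside the prisms over the $i$-cells. There is room to do so with $t_j\to0$. We now have a short homotopy over $Z_0\cup Z^{(i)}$ which extends continuously over the $(i+1)$-cells. Its bound depends only on the previous bound, and not on $h$.

To prove (1), run this construction for $i=0,\dots,k-1$, ending with a bound $C''$. For large $j$, stretch the time interval to $[0,h]$. Theorem~\ref{inputs}(1), rescaled, fills each cube $\tau\times[0,h]$ with Lipschitz constant $O(C''L_j+1/h)$. So for every $h$ and all $j\ge j(h)$ we have a $C'L_j$-Lipschitz extension to $\sigma\times[0,h]$, with $C'$ independent of $h$. Letting $h$ tend to zero slowly with $j$ proves (1). Now that (1) is known in dimension $k$, running the construction for $i=0,\dots,k$ proves (2).
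\end{proof}

\begin{proposition}\label{insert}
For each $C\ge1$ there is $C^+\ge C$ such that for each $\theta\in(0,1/2)$ there is $\gamma>0$ with the following property. Let $R\ge1/\gamma$, and let $F,G\colon I^m\to Y$ be $CR$-Lipschitz maps with
\[
\dist\big(\delta_{1/R}(F^*e),\delta_{1/R}(G^*e)\big)\le\gamma .
\]
Then there is a $C^+R$-Lipschitz homotopy $I^m\times I\to Y$, stationary on $\bdy I^m$, from $G$ to a map which equals $F$ on $[\theta,1-\theta]^m$.
\end{proposition}

We call this \emph{inserting} $F$ into $G$.

\begin{proof}
Take $C^+=2C'$, with $C'\ge C$ from Lemma~\ref{short}. If no $\gamma$ works, there are counterexamples $F_j$, $G_j$, $R_j$ for $\gamma=1/j$. Along a subsequence, $F_j$ and $G_j$ have a common limit at the scales $R_j$. Let $H_j$ be a short homotopy from $G_j$ to $F_j$ with bound $C'$. Once $t_j\le\theta$, the homotopy
\[
(x,s)\mapsto H_j\big(x,\min(s,t_j,\dist(x,\bdy I^m))\big)
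\]
has the required properties. This is a contradiction.
\end{proof}

\section{Which profiles come from $L$-Lipschitz maps?}

We are ready to recover the exact Lipschitz constant from a profile. We first show that it is governed by a pointwise condition, and then apply this to degrees and to homotopy groups.

\subsection{A pointwise condition}

\begin{definition}
Let $\KK$ be the set of constant profiles on $I^m$ which, for some scales $L_j\to\infty$, are limits of maps $F_j$ with $\limsup\Lip F_j/L_j\le1$. A profile $\varphi$ on a Riemannian $m$-manifold is \emph{admissible} if $\varphi(x)$, written in an orthonormal frame, lies in $\KK$ for almost every $x$.
\end{definition}

The set $\KK$ is bounded. Restricting to a small rotated or reflected cube shows that it is $O(m)$-invariant, so the choice of frame does not matter.

\begin{theorem}\label{local}
Let $X$ be a closed Riemannian $m$-manifold, let $Y$ be scalable, and let $f_j\colon X\to Y$ be a bounded sequence with limit $\varphi$.
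\begin{enumerate}
\item If $\limsup\Lip f_j/L_j\le1$, then $\varphi$ is admissible.
\item If $\varphi$ is admissible, then $\limsup\|[f_j]\|/L_j\le1$.
\end{enumerate}
\end{theorem}

The definition of $\KK$ asks only for one sequence of scales, while (2) concerns an arbitrary sequence. The following lemma bridges the gap.

\begin{lemma}\label{tiles}
There is $C_0$ such that for all $\xi\in\KK$ and $\eps,\theta\in(0,1)$, and all large $L$, there is a $C_0L$-Lipschitz map $F_L\colon I^m\to Y$ which is locally $(1+\eps)L$-Lipschitz outside a closed set of measure at most $\theta$. These maps have limit $\xi$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Let $G_L$ be the $AL$-Lipschitz map of Proposition~\ref{shadows}(2), where $A\ge2$ is uniform over $\KK$. Apply Proposition~\ref{insert} with $C=A$ and collar width $\theta/4m$, and put $C_0=A^+$.

Restrict $G_L$ to any subcube of side $R/L$, and rescale that cube to $I^m$. We get an $AR$-Lipschitz map whose profile at scale $R$ differs from $\xi$ by differentials of forms of norm at most $A/R$. So it is within $\gamma/2$ of $\xi$ if $R$ is large. By the definition of $\KK$, we can fix such an $R\ge1/\gamma$ together with a $(1+\eps)R$-Lipschitz map $F$ whose profile at scale $R$ is also within $\gamma/2$ of $\xi$.

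Pack $I^m$ with $\lfloor L/R\rfloor^m$ cubes of side $R/L$, and insert $F$ into $G_L$ on each of them. This defines $F_L$. The collars have measure at most $\theta/2$, and the uncovered region has measure tending to zero. The insertions together form a homotopy of duration $R/L$ with bound $C_0$. Hence $F_L$ has the same limit as $G_L$, which is $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Let $x$ be a Lebesgue point of $\varphi$. Identify $I^m$ with a unit cube centered at $0$ in $T_xX$, and let $u_r(y)=\exp_x(ry)$. As $r\to0$, the map $u_r$ multiplies distances by $(1+o(1))r$, and $\delta_{1/r}u_r^*\varphi\to\varphi(x)$ in $L^1$. For fixed $r$, the maps $f_j\circ u_r$ have limit $\delta_{1/r}u_r^*\varphi$ at the scales $rL_j$. A diagonal argument now proves (1).

For (2), fix $\eps\in(0,1)$. Choose $C\ge C_0$ so that $f_j$ is $(C/2)$-bounded. Let $\theta$ be small, and take $C^+$ and $\gamma$ from Proposition~\ref{insert}. By the Vitali covering theorem, all of $X$ but volume $\theta$ is covered by finitely many disjoint cubes $u_r(I^m)$ with the following properties. The center $x$ has $\varphi(x)\in\KK$, the map $u_r$ multiplies distances by $r$ up to a factor of $1+\eps$, and
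\[
\dist(\delta_{1/r}u_r^*\varphi,\varphi(x))<\gamma/2 .
\]
For each cube, take the map $F_{rL_j}$ given by Lemma~\ref{tiles} for $\xi=\varphi(x)$. When $j$ is large, we may insert it into $f_j\circ u_r$.

This produces a map homotopic to $f_j$ which is $2C^+L_j$-Lipschitz. It is locally $(1+\eps)^2L_j$-Lipschitz outside a closed set of volume at most $c(X)\theta$. Since $C^+$ does not depend on $\theta$, we could have chosen $\theta$ small enough for Theorem~\ref{truncation} to apply. Thus $\|[f_j]\|\le(1+\eps)^3L_j$ for all large $j$.
\end{proof}

\subsection{The asymptotic degree}

In this subsection we do not assume in advance that $Y$ is scalable.

\begin{theorem}\label{degree}
Let $X$ and $Y$ be closed, connected, oriented Riemannian $m$-manifolds, with $Y$ simply connected. If $Y$ is formal, or if $X=Y$, then
\[
\lim_{L\to\infty}\frac{\deg_L(X,Y)}{L^m}\quad\text{exists.}
\]
\end{theorem}

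\begin{proof}
Let $\lambda$ be the upper limit, which we may assume is positive. Choose $L_j$-Lipschitz maps $f_j$ with $L_j\to\infty$ and $L_j^{-m}\deg f_j\to\lambda$.

We claim that $Y$ is scalable. If $X=Y$, this is Theorem~\ref{known}. If $Y$ is formal, we argue as in~\cite[Section 3]{BM}. Choose smooth closed forms $\omega_a$ representing the classes $a\in H^n(Y)$, linearly in $a$. Along a subsequence, the forms $L_j^{-n}f_j^*\omega_a$ have weak limits $\varphi(a)$. The rescaled pullbacks of an exact form tend weakly to zero, and $\omega_a\wedge\omega_b-\omega_{ab}$ is exact. So $\varphi$ is multiplicative. Its value on the fundamental class has integral $\lambda>0$. At some point of $X$, it therefore gives a homomorphism $H^*(Y)\to\bigwedge^*\R^m$ which is nonzero in degree $m$. This is injective by Poincar\'e duality, and Theorem~\ref{inputs}(4) proves the claim.

Pass to a subsequence so that $f_j$ has a limit profile $\varphi$. It is admissible by Theorem~\ref{local}(1). We now reproduce it at other scales. Fix $\eps>0$. Let $b$ be an integer bounding the ratios in $\mathcal P$, choose an integer $k_0\ge1/\eps$, and let $\mathcal Z=\{kz_0:k_0\le k\le bk_0\}$. For all large $T$, the interval $[T,(1+\eps)T]$ contains a product $pz$ with $p\in\mathcal P$ and $z\in\mathcal Z$. To see this, take the largest $p$ with $pk_0z_0\le T$, and then the least $k$ with $pkz_0\ge T$. Since $\mathcal Z$ is finite, Theorem~\ref{inputs}(2) and (3) give self-maps $h_{pz}$ of $Y$ which multiply $H^n(Y)$ by $(pz)^n$ and have $\Lip h_{pz}\le C(\eps)\,pz$.

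Let $L_i'\to\infty$ be arbitrary. Choose $j=j(i)\to\infty$ so slowly that $L_i'/L_j\to\infty$. For large $i$ we can then choose $p$ and $z$ with
\[
(1+\eps)^{-2}L_i'\le M_i:=pzL_j\le(1+\eps)^{-1}L_i' .
\]
The maps $g_i=h_{pz}\circ f_j$ are $C(\eps)$-bounded at the scales $M_i$. For $a\in H^n(Y)$, the forms $(pz)^{-n}h_{pz}^*e(a)-e(a)$ are exact and uniformly bounded, so they have uniformly bounded primitives $\zeta_i$. Hence
\[
M_i^{-n}g_i^*e(a)-L_j^{-n}f_j^*e(a)=d\big(L_j^{-n}f_j^*\zeta_i\big),
\]
and the form in parentheses is $O(1/L_j)$. Thus $g_i$ also has limit $\varphi$.

By Theorem~\ref{local}(2), $g_i$ is homotopic to an $L_i'$-Lipschitz map for large $i$. Its degree is $(pz)^m\deg f_j=(\lambda+o(1))M_i^m$. So the lower limit is at least $(1+\eps)^{-2m}\lambda$, and $\eps$ was arbitrary.
\end{proof}

For scalable $Y$, Theorem~\ref{local} also identifies the limit. It is the maximum of $\int_X\varphi(\nu)$, where $\nu$ is the fundamental cohomology class, over the admissible profiles $\varphi$ which are limits of bounded sequences.

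\subsection{The limit shape of a homotopy group}

On a sphere every profile is a limit, so the answer takes a simpler form. Put
\[
\Sigma=\{\per(\varphi):\varphi\text{ is an admissible profile on }S^m\}.
\]

\begin{theorem}\label{shape}
Let $Y$ be scalable, let $m\ge2$, and give $S^m$ any Riemannian metric. There are linear dilations $\delta_t$ of $\pi_m(Y)\otimes\R$ and a continuous function $N$ on this space, positive away from $0$, with $N(\delta_tw)=tN(w)$ and
\[
\|\alpha\|/N(\alpha)\to1\quad\text{as }\alpha\to\infty\text{ in }\pi_m(Y).
\]
Moreover $\#\{\alpha:\|\alpha\|\le L\}=(c+o(1))L^D$, where $c>0$ and $\det\delta_t=t^D$.
\end{theorem}

The proof shows that $\{N\le1\}=\Sigma$. It also shows that $c$ is the order of the torsion subgroup times the volume of $\Sigma$, where the image of $\pi_m(Y)$ is given covolume $1$.

\begin{proof}
We may assume that $\pi_m(Y)$ is infinite. Take the dilations of Proposition~\ref{periods}, and suppose that
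\begin{equation}\label{approach}
L_j\to\infty,\qquad\alpha_j\in\pi_m(Y),\qquad\delta_{1/L_j}\alpha_j\to w .
\end{equation}
Every vector $w$ arises in this way, because $\delta_{1/L}$ contracts the lattice.

If $\liminf\|\alpha_j\|/L_j\le1$, then nearly optimal representatives have an admissible limit along a subsequence, by Theorem~\ref{local}(1). Its period is $w$, so $w\in\Sigma$.

Conversely, let $w=\per(\varphi)$ with $\varphi$ admissible. Proposition~\ref{shadows}(1) gives a bounded sequence $g_j$ with limit $\varphi$. The classes $\alpha_j-[g_j]$ are negligible, and we add them to $g_j$ in balls of radius tending to zero. The new sequence is bounded, represents $\alpha_j$, and still has limit $\varphi$. By Theorem~\ref{local}(2), $\limsup\|\alpha_j\|/L_j\le1$.

Applying these two statements at the scales $tL_j$, we see that~\eqref{approach} implies
\begin{equation}\label{limit}
\|\alpha_j\|/L_j\to N(w):=\inf\{t>0:\delta_{1/t}w\in\Sigma\},
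\end{equation}
and that $\Sigma=\{N\le1\}$. The function $N$ is homogeneous, and it is finite by Proposition~\ref{shadows}(3). Admissible profiles are uniformly bounded, so $\Sigma$ is bounded by weak compactness and Proposition~\ref{periods}. Thus $N(w)>0$ for $w\ne0$. To see that $N$ is continuous, let $w_i\to w$. Using~\eqref{limit}, choose $L_i\ge i$ and $\alpha_i$ so that $\delta_{1/L_i}\alpha_i$ is within $1/i$ of $w_i$ and $\|\alpha_i\|/L_i$ is within $1/i$ of $N(w_i)$. Applying~\eqref{limit} to this sequence gives $N(w_i)\to N(w)$.

If $\alpha_j\to\infty$, take $L_j=N(\alpha_j)$. The points $\delta_{1/L_j}\alpha_j$ lie in the compact set $\{N=1\}$, so~\eqref{limit} gives $\|\alpha_j\|/N(\alpha_j)\to1$. Finally, the dilates of $\{N=1\}$ are disjoint, so this set has measure zero. Hence $\delta_L\Sigma$ contains $(\vol\Sigma+o(1))L^D$ lattice points. For each $\eps>0$ and large $L$, the ball $\{\|\alpha\|\le L\}$ lies between $\{N\le(1-\eps)L\}$ and $\{N\le(1+\eps)L\}$. The count follows.
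\end{proof}

For example, let $Y=S^2\vee S^2$ and $m=3$. A profile on $S^3$ is a pair of bounded closed $2$-forms $\omega_1,\omega_2$. Its period is recorded by the three helicity integrals $\int\omega_i\wedge d^{-1}\omega_j$, $i\le j$, each of weight $4$. So $\Sigma$ is the body swept out by these integrals as $(\omega_1,\omega_2)$ ranges over the admissible pairs, and the number of classes with $\|\alpha\|\le L$ is asymptotic to $(\vol\Sigma)L^{12}$.

\section{Future Directions}

\subsection{Targets which are not formal}

Theorem~\ref{degree} does not cover maps between two different manifolds when the target is not formal. Our change of scale uses self-maps of $Y$, which may then be unavailable.

\begin{question}
Does $\deg_L(X,Y)/L^m$ converge for every pair of closed oriented Riemannian $m$-manifolds?
\end{question}

For self-maps of a formal manifold which is not scalable, the limit is zero, and the true order of growth involves logarithms~\cite{BGM}. Our methods say nothing about the leading term at that order.

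\subsection{Computing the limits}

We know little about the set $\KK$ beyond its symmetry, and we have not evaluated any of the limits. We also have no rate of convergence, since Proposition~\ref{insert} is proved by compactness. A first step toward a rate would be to find the best dependence of $\eta$ on $\eps$ in Theorem~\ref{brake}.

\appendix

\section{Homotopy periods and shadows}\label{app:models}

This appendix derives Propositions~\ref{periods} and~\ref{shadows} from standard rational homotopy theory and the shadowing principle.

Let $q\colon\MM=\bigwedge V\to H^*(Y)$ be the bigraded minimal model of the cohomology algebra~\cite{HS}. Thus $V=\bigoplus V_i^n$, where $n\ge2$ is the degree and $i\ge0$. The differential lowers the second grading by one, and $q$ is a quasi-isomorphism which vanishes on $V_i$ for $i>0$. Multiplying $V_i^n$ by $t^{n+i}$ defines an automorphism $\rho_t$ of $\MM$, and $(\delta_t\varphi)\circ q=\varphi\circ q\circ\rho_t$ for every profile $\varphi$. The map $e\circ q$ is a minimal model for $Y$. It is homotopic to a model $\mu$ with values in piecewise smooth forms.

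\begin{proof}[Proof of Proposition~\ref{periods}]
A fixed bi-Lipschitz homeomorphism lets us take $S$ to be round. Let $\omega$ be its volume form, scaled to have integral $1$. Since $\R\oplus\R\omega\subset\Omega_\flat(S)$ is a quasi-isomorphism, homotopy classes of homomorphisms $\psi\colon\MM\to\Omega_\flat(S)$ correspond to linear functionals $P(\psi)$ on $V^k$. The map $f\mapsto P(f^*\mu)$ identifies $\pi_k(Y)\otimes\R$ with the dual of $V^k$. Let $\delta_t$ be the transpose of $\rho_t$, and let $\per(\varphi)=P(\varphi\circ q)$. The two identities follow at once.

For continuity we use Sullivan's formula for homotopy periods~\cite[Section 11]{Sullivan}; see also~\cite[Section 3]{Plato}. Embed $\bigwedge V^{<k}$ in an acyclic Sullivan algebra by adjoining finitely many generators $\bar v$, of degrees between $1$ and $k-2$. Extend $\psi$ over these generators in order, by
\[
\psi(\bar v)=d^*G\,\psi(d\bar v),
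\]
where $G$ is the Green operator of the Hodge Laplacian. This is possible because closed forms of degree between $2$ and $k-1$ on $S$ are exact. For $v\in V^k$, choose $c_v$ in the acyclic algebra with $dc_v=dv$. Then
\begin{equation}\label{sullivan}
P(\psi)(v)=\int_S\big(\psi(v)-\psi(c_v)\big).
\end{equation}
The operator $d^*G$ has a kernel of size $O(|x-y|^{1-k})$, so it is bounded and weak-$*$ continuous on $L^\infty$. Thus the integrand is built by finitely many operations, each of which preserves weak convergence of bounded sequences of flat forms.
\end{proof}

We use the shadowing principle in the following form. It is proved in~\cite[Section 4]{Plato}; see~\cite[Section 6]{BM} for flat forms. Fix norms on the spaces $V^n$.

\begin{theorem}[Shadowing principle]\label{plato}
Let $Z$ be a finite simplicial complex. There is $A=A(Z,Y)$ with the following property. Let $L\ge1$, and let $\psi\colon\MM\to\Omega_\flat(Z)$ be a homomorphism with $\|\psi(v)\|_\infty\le L^n|v|$ for $v\in V^n$, which is homotopic to $f^*\mu$ for some map $f$. Then $f$ is homotopic to an $AL$-Lipschitz map $g$. Moreover, $g^*\mu$ and $\psi$ are the two ends of a homomorphism $\Phi\colon\MM\to\Omega_\flat(Z\times[0,1/L])$ with $\|\Phi(v)\|_\infty\le(AL)^n|v|$ for $v\in V^n$.
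\end{theorem}

For $a\in H^n(Y)$, choose a cocycle $z\in\MM$ with $q(z)=a$. Integrate $\Phi(z)$ over the time interval, and recall that $\mu(z)-e(a)$ has a flat primitive on $Y$. This gives
\begin{equation}\label{close}
g^*e(a)-\psi(z)=d\beta,\qquad\|\beta\|_\infty=O(L^{n-1}).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{shadows}]
For (2), apply Theorem~\ref{plato} to $\psi=(\delta_L\xi)\circ q$, with a constant multiple of $L$ in place of $L$. Since the cube is contractible, we may take $f$ constant. The conclusion is~\eqref{close}.

For (1), choose $\alpha\in\pi_k(Y)$ so that $b=\alpha-\delta_L\per(\varphi)$ lies in a fixed bounded set. Modify $(\delta_L\varphi)\circ q$ by adding $b(v)\omega$ to its value on each $v\in V^k$. For reasons of degree the result $\psi$ is still a homomorphism, and $P(\psi)=\alpha$ by~\eqref{sullivan}. Theorem~\ref{plato} gives an $O(L)$-Lipschitz map in the class $\alpha$. By~\eqref{close}, these maps have limit $\varphi$ as $L\to\infty$.

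For (3), choose $\alpha_1,\dots,\alpha_r\in\pi_k(Y)$ which form a basis of $\pi_k(Y)\otimes\R$. The derivative of $\delta_t$ at $t=1$ is invertible, so by the inverse function theorem
\[
U=\Big\{\sum_i(\delta_{t_i}\alpha_i-\alpha_i):\tfrac12<t_i<2\Big\}
\]
is a neighborhood of $0$. If $\delta_{1/L}\alpha\in U$, then the image of $\alpha$ is the sum of the $2r$ vectors $\delta_{Lt_i}\alpha_i$ and $\delta_L(-\alpha_i)$. Apply the argument for (1) to the profiles of fixed representatives of $\pm\alpha_i$. It shows that each of these vectors is a bounded distance from a class of norm $O(L)$. So $\alpha$ is a sum of $2r$ such classes and one element of a fixed finite set. Placing representatives in disjoint balls gives $\|\alpha\|=O(L)$.
\end{proof}

\section{A vector field which expands a set of small measure}\label{app:field}

Proposition~\ref{field} is dual to the fact that a matrix field with controlled divergence cannot concentrate on a small set while staying near the positive definite matrices. This phenomenon is not new. It goes back to De Philippis and Rindler~\cite{DR}, and it has been developed by heat flow methods in~\cite{GR,DGPR}. We give a short proof, also by heat flow, of the form that we need.

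In this appendix matrices carry the Euclidean norm, and the divergence is taken row by row. Let $\lambda(\sigma)=\min_{|u|=1}\sigma u\cdot u$, with positive and negative parts $\lambda^\pm$. This function is concave and positively homogeneous, and $|\sigma u|\ge\lambda(\sigma)|u|$.

\begin{lemma}\label{concentration}
For each $\kappa>0$ there is $\eta>0$ such that if $|\Omega|\le\eta$ and $\sigma$ is a matrix field on $\R^m$ with $\sigma,\Div\sigma\in L^1$, then
\[
\int_\Omega\lambda^+(\sigma)\le\int_{\R^m}\lambda^-(\sigma)+\kappa\int_{\R^m}\big(|\sigma|+|\Div\sigma|\big).
\]
\end{lemma}

\begin{proof}
Put $g=\Div\sigma$ and $\rho=|\sigma|+|g|$, and normalize so that $\int\rho=1$. For $0\le t<1$, let $\sigma_t$, $g_t$ and $\rho_t$ be the convolutions with the Gaussian of covariance $1-t$ times the identity. Put $z_t=\sigma_t/\rho_t$. Then $|z_t|\le1$, $|g_t|\le\rho_t$ and $\rho_0\le1$.

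Let $B_1$ be a random point with density $\rho$, and let $s\mapsto B_{1-s}$ be a Brownian motion started there. In forward time this process satisfies
\[
dB_t=\nabla\log\rho_t(B_t)\,dt+dW_t
\]
for a Brownian motion $W$. By Bayes' rule, $Z_t=z_t(B_t)$ is the martingale of conditional expectations of $Z_1=(\sigma/\rho)(B_1)$. Since $|Z_1|\le1$, It\^o's isometry gives $\mathbb E\int_0^1|\nabla z_t(B_t)|^2dt\le1$. The equation $\Div\sigma_t=g_t$ reads
\[
z_t\nabla\log\rho_t=g_t/\rho_t-\Div z_t,
\]
so $|z_t\nabla\log\rho_t|^2\le2+2m|\nabla z_t|^2$.

Let $\tau$ be the first time $t<1$ at which $\lambda(Z_t)\le\kappa/2$, and let $\tau=1$ if there is none. The last two estimates give
\[
\mathbb E\int_0^\tau|\nabla\log\rho_t(B_t)|^2dt\le J:=\frac{8+8m}{\kappa^2}.
\]
By It\^o's formula,
\[
d\log\rho_t(B_t)=\nabla\log\rho_t\cdot dW_t+\tfrac12|\nabla\log\rho_t|^2dt .
\]
Also $\rho_t(B_t)\to\rho(B_1)$ in probability as $t\to1$, since $B_1$ is almost surely a Lebesgue point of $\rho$. Hence $\mathbb E[\mathbf 1_{\tau=1}\log^+\rho(B_1)]\le\sqrt J+J/2$. For every $R>1$ it follows that
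\[
\mathbb P(\tau=1,\ B_1\in\Omega)\le\frac{\sqrt J+J/2}{\log R}+R|\Omega| .
\]
We choose $R$ and then $\eta$ so that this is at most $\kappa/2$.

On the event $\{\tau<1\}$, concavity and optional stopping give
\[
\mathbb E[\mathbf 1_{\tau<1}\lambda(Z_1)]\le\mathbb E[\mathbf 1_{\tau<1}\lambda(Z_\tau)]\le\kappa/2 .
\]
Since $\lambda^+=\lambda+\lambda^-$ and $\lambda^+(Z_1)\le1$, we conclude that
\[
\int_\Omega\lambda^+(\sigma)=\mathbb E[\mathbf 1_\Omega(B_1)\lambda^+(Z_1)]\le\kappa+\mathbb E\,\lambda^-(Z_1)=\kappa+\int_{\R^m}\lambda^-(\sigma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{field}]
Consider the pairs $(v,A)$ of bounded measurable vector and matrix fields such that $|v|\le\kappa$, and $A$ is within $\kappa$ of $\mathcal S_1$ on $\Omega$ and within $\kappa$ of $\mathcal S_0$ elsewhere. They form a convex, weak-$*$ compact subset of $L^\infty$. We must show that it meets the weak-$*$ closed subspace $\{A=Dv\}$.

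If it does not, the Hahn--Banach theorem gives $(g,\sigma)\in L^1$ such that the functional $\int(g\cdot v+\sigma\cdot A)$ vanishes on the subspace and is positive on the convex set. The first property says that $g=\Div\sigma$. Minimizing over the convex set point by point, we see from the second that
\[
\int_\Omega\lambda^+(\sigma)-\int_{\R^m}\lambda^-(\sigma)-\kappa\int_{\R^m}\big(|\sigma|+|g|\big)>0 .
\]
This contradicts Lemma~\ref{concentration}.
\end{proof}

\end{document}
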